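\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hh}{\widehat h}
\newcommand{\En}{E^{[n]}}
\newcommand{\dd}[1]{\partial^{[#1]}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{H}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{On asymptotic cohomology and partial ampleness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a line bundle on a projective variety of dimension $d$ over a perfect field. We prove that $L$ is $q$-ample if and only if the asymptotic cohomological functions $\hh^i$ with $i>q$ vanish near $L$. This answers a question of Totaro; the case $q=0$ is the ampleness criterion of de Fernex, K\"uronya and Lazarsfeld. More precisely, if $q>0$ is the least integer for which $L$ is $q$-ample and $A$ is ample, then $\hh^q(L-tA)\geq ct^d$ for some $c>0$ and all small $t>0$, and the exponent is optimal. The proof has parallels with the positivity argument of Dao and Smirnov for generalized Hilbert--Kunz multiplicity, with differential operators in place of the Frobenius map. It also characterizes the Frobenius amplitude of a vector bundle by limits of Hilbert--Kunz type.
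\end{abstract}

\maketitle

\section{Introduction}

Serre's vanishing theorem suggests a hierarchy of positivity conditions, in which cohomology is required to vanish only above a given degree. The idea goes back to Andreotti and Grauert (\cite{AG}). Its algebraic form was studied by Demailly, Peternell and Schneider (\cite{DPS}), and the foundations of the theory were laid by Totaro (\cite{Tot}).

Let $X$ be a projective variety of dimension $d$ over a perfect field, and let $q\geq0$. A line bundle $L$ is \emph{$q$-ample} if for every coherent sheaf $\cG$ one has
\[
\CH^i(X,L^n\otimes\cG)=0\qquad\text{for all } i>q \text{ and } n\gg0.
\]
We call the least such $q$ the \emph{amplitude} of $L$. Thus the ample bundles are those of amplitude $0$.

Instead of asking for vanishing, one may measure growth. K\"uronya (\cite{Kur}) introduced the \emph{asymptotic cohomological functions}
\[
\hh^i(L)=\limsup_{n\to\infty}\frac{h^i(X,L^n)}{n^d/d!}.
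\]
They are homogeneous of degree $d$, so they make sense for $\mathbb Q$-line bundles, which we write additively. We say that $\hh^i$ \emph{vanishes near} a class in $N^1(X)_{\mathbb R}$ if it vanishes on every $\mathbb Q$-line bundle whose class lies in some neighborhood of the given one. Over $\mathbb C$, K\"uronya showed that $\hh^i$ extends to a continuous function on $N^1(X)_{\mathbb R}$, so this has the expected meaning.

De Fernex, K\"uronya and Lazarsfeld (\cite{dFKL}) proved that $L$ is ample exactly when all $\hh^i$ with $i>0$ vanish near $L$, and Murayama (\cite{Mur}) extended their theorem to arbitrary fields. Totaro asked in \cite[Section~11]{Tot} whether, in characteristic zero, the same criterion with $i>q$ characterizes $q$-ampleness. Two other natural criteria are known to fail: the analogue of Kleiman's criterion (\cite{Tot}) and the existence of a partially positive metric (\cite{Ott}).

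The answer is positive for $q=d-1$, by Totaro's description of $(d-1)$-ampleness in terms of the pseudoeffective cone. On toric varieties both conditions can be described combinatorially (\cite{HKP,BOP}). To our knowledge the question has remained open for $0<q<d-1$, already on smooth threefolds. The difficulty is to rule out cohomology which is nonzero but has dimension $o(n^d)$.

Our guiding principle comes from local algebra. Over a complete intersection of characteristic $p$, Dao and Smirnov (\cite{DS}) studied the normalized lengths of the local cohomology of the Frobenius pull-backs of a module. For modules of finite projective dimension on the punctured spectrum, they showed that the limit in the extreme degree is zero only when the cohomology itself vanishes (\cite[Corollary~4.10]{DS}). We establish the same principle for line bundles.

\begin{thm}\label{main}
Let $X$ be a projective variety of dimension $d$ over a perfect field, $A$ an ample line bundle, and $q\geq0$. For a line bundle $L$ the following are equivalent:
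\begin{enumerate}
\item $L$ is $q$-ample,
\item $\hh^i$ vanishes near $L$ for all $i>q$,
\item $\hh^i(L-tA)=o(t^d)$ for all $i>q$, as $t\to0$ through positive rationals.
\end{enumerate}
Moreover, if $L$ has amplitude $q>0$, then there is $c>0$ such that $\hh^q(L-tA)\geq ct^d$ for all small rational $t>0$.
\end{thm}

Corollary~\ref{real} gives the version for real classes. The exponent $d$ is optimal for every $q$ (Example~\ref{sharp}). Even for $q=0$, condition (3) asks for less than the vanishing assumed in \cite{dFKL,Mur}.

The theorem is deduced from an estimate for individual cohomology groups, Theorem~\ref{growth}. In characteristic zero it reads as follows.

\begin{thm}\label{effective}
Suppose that the ground field has characteristic zero, $A$ is very ample, and $L$ has amplitude $q>0$. Then there are $c,C,\eps>0$ such that
\[
h^q(X,L^n\otimes A^{-j})\geq cj^d\qquad\text{whenever } C\leq j\leq\eps n.
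\]
\end{thm}

In characteristic $p$ the argument also applies to the Frobenius pull-backs $F^{e*}E$ of a vector bundle. Putting them in place of $L^n$ in the definition of amplitude, one obtains Arapura's \emph{Frobenius amplitude} (\cite{Ara}).

\begin{cor}\label{frob}
Suppose that the ground field has characteristic $p>0$, $\OO(1)$ is very ample, and $E$ is a vector bundle on $X$. Then the limits
\[
\varphi^i_E(t)=\lim_{e\to\infty}\frac{h^i\big(X,(F^{e*}E)(-\lfloor tp^e\rfloor)\big)}{p^{ed}}
\]
exist. The Frobenius amplitude of $E$ is at most $q$ if and only if $\varphi^i_E(t)=0$ for all $i>q$ and all small $t>0$.
\end{cor}

Two ideas in our proof have counterparts in \cite{DS}. First, the top nonvanishing cohomology is right exact, so it can be bounded below by passing to quotients (\cite[Lemma~4.1]{DS}). Second, a variety can be compared with a hypersurface by cutting a thickening of the hypersurface into layers (\cite[Theorem~4.4]{DS}). The layers by themselves give only an upper bound for the cohomology of the thickening. To get a lower bound we separate them by differential operators, which act on $L^n$ with poles independent of $n$. The induction starts from a form of Bernstein's inequality, for which we adapt Joseph's proof (see \cite[Chapter~9]{Cou}, and \cite{Bav} for the inequality in characteristic $p$). Differential operators have served as a substitute for Frobenius before, for instance in \cite{BJN}.

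\section{Preliminaries}

Throughout, $k$ is a perfect field, varieties are integral and projective over $k$, and $h^i=\dim_k\CH^i$. We fix a variety $X$ of dimension $d$ with a very ample line bundle $\OO(1)$. The following notation lets us treat ordinary and Frobenius powers together.

\begin{defn}
We work in one of two settings.
\begin{enumerate}
\item[(P)] $E$ is a line bundle, $\Sigma=\{1,2,3,\dots\}$, and $\En=E^{\otimes n}$.
\item[(F)] $k$ has characteristic $p>0$, $E$ is a vector bundle, $\Sigma=\{1,p,p^2,\dots\}$, and $E^{[p^e]}=F^{e*}E$, where $F$ is the absolute Frobenius.
\end{enumerate}
The letter $n$ always denotes an element of $\Sigma$. We call $E$ \emph{$q$-ample} if, for each coherent $\cG$, one has $\CH^i(X,\En\otimes\cG)=0$ for $i>q$ and $n\gg0$. The least such $q\geq0$ is the \emph{amplitude} of $E$.
\end{defn}

In both settings the transition matrices of $\En$ are obtained by raising the entries of those of $E$ to the $n$th power. In particular, $\En$ commutes with pull-back. Pull-backs of $E$ and $\OO(1)$ will be denoted by the same symbols.

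We recall a standard estimate, which also gives the homogeneity of $\hh^i$.

\begin{lemma}\label{estimate}
Let $\cG$ be a coherent sheaf with support of dimension at most $s$. For line bundles $M_1,\dots,M_N$ and $a\in\mathbb Z^N$ put $M^a=\bigotimes M_l^{a_l}$. Then $h^i(\cG\otimes M^a)=O((1+|a|)^s)$, and changing one $a_l$ by $1$ changes this number by $O((1+|a|)^{s-1})$.
\end{lemma}
\begin{proof}
For $s=0$ the number is constant. For $s>0$, write $M_l=\OO(D-D')$ with effective Cartier divisors that avoid the associated points of $\cG$. The sheaf $\cG\otimes M^a(-D')$ embeds in both $\cG\otimes M^a$ and $\cG\otimes M^a\otimes M_l$. The cokernels are the restrictions of these two sheaves to $D'$ and $D$, respectively. Induction on $s$ gives the second assertion, and summation gives the first.
\end{proof}

A coherent sheaf $\cG$ is \emph{$r$-regular} if $\CH^i(\cG(r-i))=0$ for all $i>0$. In this case it is $(r+1)$-regular, $\cG(r)$ is globally generated, and the maps $\CH^0(\cG(r))\otimes\CH^0(\OO(l))\to\CH^0(\cG(r+l))$ are onto for $l\geq0$ (\cite[Section~1.8]{Laz}). Fujita's vanishing theorem (\cite{Fuj}) provides an integer $\rho\geq1$ such that every nef line bundle on $X$, including $\OO_X$, is $\rho$-regular. We fix such a $\rho$. The next lemma uses a resolution constructed by Arapura (\cite{Ara}).

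\begin{lemma}\label{regular}
Let $\cF$ be a vector bundle with $\CH^i(\cF(-r-l\rho))=0$ for all $i>q$ and $0\leq l\leq d$. Then $\CH^i(\cF\otimes\cG)=0$ for all $i>q$ and every $r$-regular sheaf $\cG$.
\end{lemma}
\begin{proof}
By the properties just listed, the kernel $\cG_1$ of the surjection $\CH^0(\cG(r))\otimes\OO(-r)\to\cG$ is $(r+\rho)$-regular. Iterating, we get $(r+l\rho)$-regular sheaves $\cG_l$ and, for $i>q$, injections
\[
\CH^i(\cF\otimes\cG)\hookrightarrow\CH^{i+1}(\cF\otimes\cG_1)\hookrightarrow\cdots\hookrightarrow\CH^{i+d}(\cF\otimes\cG_d)=0.\qedhere
\]
\end{proof}

We will use the main theorem of Totaro (\cite[Theorem~6.3]{Tot}).

\begin{thm}\label{totaro}
Suppose that $k$ has characteristic zero and $\OO(1)$ is a sufficiently high power of an ample line bundle. For a line bundle $L$ the following are equivalent:
\begin{enumerate}
\item $L$ is $q$-ample,
\item for some $n>0$ one has $\CH^{q+l}(X,L^n(-d-l))=0$ for all $l\geq1$,
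\item there is $\lambda>0$ such that $\CH^i(X,L^n(-j))=0$ for all $i>q$, $j>0$ and $n\geq\lambda j$.
\end{enumerate}
\end{thm}

Here is the form in which we need it. The proof in characteristic $p$ is a variant of arguments of Arapura and Totaro. Note that the condition $1\leq j\leq\eps n$ forces $n\geq1/\eps$, so decreasing $\eps$ discards any finite set of values of $n$.

\begin{prop}\label{uniform}
Let $q\geq0$.
\begin{enumerate}
\item If $E$ is $q$-ample and $\cG$ is coherent, then there is $\eps>0$ such that $\CH^i(X,\En\otimes\cG(-j))=0$ for all $i>q$ and $1\leq j\leq\eps n$.
\item Assume characteristic zero or setting \textup{(F)}. There is an integer $a$ with the following property: if, for one value of $n$, we have $\CH^i(X,\En(-j))=0$ for all $i>q$ and $1\leq j\leq a$, then $E$ is $q$-ample.
\end{enumerate}
\end{prop}
\begin{proof}
If $\cG$ is $r$-regular with $r\geq0$, then $\cG(-j)$ is $(r+j)$-regular. So by Lemma~\ref{regular}, the conclusion of (1) for $\cG=\OO_X$ implies it for all $\cG$, and hence also implies $q$-ampleness.

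Both assertions for $\OO(N)$ imply them for $\OO(1)$: in (1) use the sheaves $\cG(u)$ with $0\leq u<N$, and in (2) multiply $a$ by $N$. In characteristic zero the proposition therefore follows from Theorem~\ref{totaro}.

Let the characteristic be $p$. In setting (P), choose $b\geq0$ with $E(b)$ nef and put $r=d+b+2$. Suppose that $p^e\geq\rho$, $0\leq u<p^e$ and $1\leq j\leq p^e$. Then $F^e_*(E^{\otimes u}(-j))$ is $r$-regular. Indeed, for $0<i\leq d$ the relevant group is
\[
\CH^i\big(E^{\otimes u}(p^e(r-i)-j)\big),
\]
which vanishes because $p^e(r-i)-j\geq bu+\rho$. By Lemma~\ref{regular} and the projection formula, if
\begin{equation}\label{seed}
\CH^i(E^{[n_1]}(-r-l\rho))=0\qquad(i>q,\ 0\leq l\leq d),
\end{equation}
then $\CH^i(E^{[n_1p^e+u]}(-j))=0$ for $i>q$. When $E$ is $q$-ample, there is $n_0$ such that \eqref{seed} holds for all $n_1\geq n_0$. Given a large $n$, take $e$ maximal with $n_0p^e\leq n$ and write $n=n_1p^e+u$. Since $p^e>n/(pn_0)$, assertion (1) follows.

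In setting (F), use the same argument with $b=u=0$. A single $n_1$ satisfying \eqref{seed} gives the vanishing for all large $n$ and $1\leq j\leq n/n_1$. This proves both (1) and (2).
\end{proof}

\section{Differential operators on cohomology}

In this section $Y$ is a variety of dimension $s\geq1$ with a finite map to $X$, so $\OO_Y(1)$ is ample. Let $K$ be its function field. A \emph{form} of degree $b>0$ is a nonzero section $\delta$ of $\OO_Y(b)$. We put
\[
\rk^i_Y(\delta;n,j)=\operatorname{rank}\Big(\CH^i(Y,\En(-j-b))\xrightarrow{\ \delta\ }\CH^i(Y,\En(-j))\Big).
\]
Replacing $\delta$ by a multiple of it cannot increase this number.

\begin{defn}
A \emph{chart} on $Y$ consists of a form $\delta_0$ with divisor $\Delta$, an \'etale map $(x_1,\dots,x_s)\colon U=Y\setminus\Delta\to\mathbb A^s$, and trivializations of $E$ and $\OO(1)$ on $U$.
\end{defn}

Charts exist, since $Y$ is generically smooth and $\OO(1)$ is ample. Fix one. There is a unique $k$-algebra map $T\colon K\to K[[\xi_1,\dots,\xi_s]]$ that is the identity modulo $(\xi)$ and sends $x_l$ to $x_l+\xi_l$. Write $T(f)=\sum_\alpha\dd\alpha(f)\xi^\alpha$. The operators $\dd\alpha$, which equal $\partial^\alpha/\alpha!$ in characteristic zero, satisfy
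\begin{equation}\label{rules}
\dd\alpha\circ f=\sum_{\gamma\leq\alpha}\dd\gamma(f)\,\dd{\alpha-\gamma},
\qquad
\dd\alpha\dd\beta=\binom{\alpha+\beta}{\alpha}\dd{\alpha+\beta}.
\end{equation}
Let $B_m$ be the $k$-span of the operators $x^\beta\dd\alpha$ with $|\alpha|+|\beta|\leq m$. These operators are linearly independent already on $k[x]$, so $\dim B_m=\binom{m+2s}{2s}$. By \eqref{rules} we have $B_mB_l\subseteq B_{m+l}$.

The first lemma is a well-known quantitative form of the simplicity of the Weyl algebra.

\begin{lemma}\label{simple}
If $0\neq P\in B_m$, then the identity operator is a sum of operators $P'PP''$ with $P',P''\in B_m$.
\end{lemma}
\begin{proof}
Write $P=\sum f_\alpha(x)\dd\alpha$, and choose $\alpha$ with $f=f_\alpha\neq0$ and $|\alpha|$ maximal. The commutator with $x_l$ lowers the $l$th index of $\dd\gamma$ by one, and gives zero if that index is zero. Taking $\alpha_l$ commutators with $x_l$ for each $l$ therefore turns $P$ into $f$. Thus $f$ is a linear combination of the operators $x^\gamma Px^{\alpha-\gamma}$.

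Let $x^\beta$ be a monomial of top degree in $f$, so that $|\beta|\leq m-|\alpha|$. By \eqref{rules}, the series $T_\xi=\sum\xi^\gamma\dd\gamma$ satisfies $T_\xi\circ f\circ T_{-\xi}=f(x+\xi)$. Comparing coefficients of $\xi^\beta$, we find that
\[
\sum_{\gamma\leq\beta}(-1)^{|\gamma|}\,\dd{\beta-\gamma}\circ f\circ\dd\gamma
\]
is a nonzero constant. The lemma follows.
\end{proof}

Let $\nu$ be the rank of $E$. For $\cF=\En(j)$, the chart identifies all the sheaves $\cF(l\Delta)$ with subsheaves of the constant sheaf $K^\nu$. We let operators act on $K^\nu$ coordinatewise. The point of the next lemma is that the resulting poles do not depend on $n$.

\begin{lemma}\label{poles}
After replacing $\delta_0$ by any sufficiently high power, every $P\in B_m$ maps $\cF(l\Delta)$ into $\cF((l+m)\Delta)$, for all $m\geq0$, $l\in\mathbb Z$ and all $\cF=\En(j)$.
\end{lemma}
\begin{proof}
Cover $Y$ by finitely many affine open sets on which $E$ and $\OO(1)$ are trivial. It suffices to treat one of them, say $V=\Spec R$. Let $g\in R$ be an equation of $\Delta$, so that $V\cap U=\Spec R_g$. For $c\geq0$ set
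\[
\fa_c=\Big\{\sum_{\alpha\neq0}r_\alpha\xi^\alpha \;\Big|\; r_\alpha\in g^{-c|\alpha|}R\Big\},
\qquad \fa=\bigcup_c\fa_c.
\]
Then $\fa_c$ is an ideal of $R[[\xi/g^c]]$, and $\fa$ is an $R_g$-module closed under products.

We claim that $T(f)-f\in\fa$ for all $f\in R_g$. The argument is that of Eisenstein's theorem on algebraic power series. Being \'etale over $k[x]$, the ring $R_g$ has a presentation $k[x,z_1,\dots,z_N]/(f_1,\dots,f_N)$ whose Jacobian matrix with respect to $z$ is invertible (\cite[Tag~00U9]{Stacks}). Put $\eta=T(z)-z$. The equations $f_l(x+\xi,z+\eta)=0$ can be rewritten as $\eta=\Phi(\xi,\eta)$. Here $\Phi$ is a vector of polynomials over $R_g$, each of whose monomials is either some $\xi_l$ or has degree at least two.

Choose $b$ such that $g^b\Phi$ has coefficients in $R$, and substitute $\xi=g^{2b}\xi'$ and $\eta=g^b\eta'$. The system
\[
\eta'=g^{-b}\Phi(g^{2b}\xi',g^b\eta')
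\]
has coefficients in $R$. Induction on the degree shows that the entries of $\eta'$ lie in $R[[\xi']]$, so those of $\eta$ lie in $\fa$. The elements $f\in R_g$ with $T(f)-f\in\fa$ form a subalgebra containing $x$ and $z$, which proves the claim.

Now choose $c$ so large that the following hold:
\begin{itemize}
\item $g^cx_l\in R$ for all $l$;
\item $T(f)-f\in\fa_c$ for a finite set of algebra generators $f$ of $R$, hence for all $f\in R$;
\item the entries of $\gamma^{-1}T(\gamma)-1$ lie in $\fa_c$ when $\gamma$ is $g$, or the transition matrix of $E$ or of $\OO(1)$ between $V$ and $U$.
\end{itemize}
The last property is preserved by integer powers of scalars and by multiplication by a scalar that has it. In characteristic $p$ it is also preserved by entrywise $p$th powers of matrices. Hence each sheaf $\cF(l\Delta)|_V$ has the form $\gamma\OO_V^\nu$ for a matrix $\gamma$ with this property.

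If $R'$ is a localization of $R$ at one nonzero element, the second condition gives $T(R')\subseteq R'[[\xi/g^c]]$. So for $v\in R'^{\,\nu}$ we have
\[
T(\gamma v)=\gamma\cdot\gamma^{-1}T(\gamma)\cdot T(v)\in\gamma R'[[\xi/g^c]]^\nu.
\]
Thus $x^\beta\dd\alpha$ maps $\cF(l\Delta)$ into $\cF((l+c|\alpha|+c|\beta|)\Delta)$ over $V$. It remains to replace $\Delta$ by $c'\Delta$ for any $c'\geq c$.
\end{proof}

From now on, charts are assumed to satisfy Lemma~\ref{poles}. The resulting maps are not $\OO_Y$-linear. They are maps of sheaves of $k$-vector spaces, so they still induce linear maps on cohomology, compatibly with sums and composition. This gives our form of Bernstein's inequality.

\begin{thm}\label{bernstein}
Let $\cF=\En(j)$ and $m\geq1$. If the natural map $\CH^i(Y,\cF(-3m\Delta))\to\CH^i(Y,\cF)$ is nonzero, then
\[
h^i(Y,\cF(-m\Delta))\cdot h^i(Y,\cF(-2m\Delta))\geq\binom{m+2s}{2s}.
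\]
\end{thm}
\begin{proof}
It suffices to show that the linear map
\[
B_m\longrightarrow\operatorname{Hom}_k\big(\CH^i(\cF(-2m\Delta)),\CH^i(\cF(-m\Delta))\big)
\]
is injective. Let $P\neq0$. By Lemma~\ref{simple}, the inclusion $\cF(-3m\Delta)\to\cF$ is a sum of composites
\[
\cF(-3m\Delta)\xrightarrow{P''}\cF(-2m\Delta)\xrightarrow{P}\cF(-m\Delta)\xrightarrow{P'}\cF.
\]
The inclusion is nonzero on $\CH^i$, and therefore so is $P$.
\end{proof}

Next we compare $Y$ with a divisor. This is the counterpart of \cite[Theorem~4.4]{DS}, with the inequality in the opposite direction.

\begin{thm}\label{layers}
Let $Y$ be normal of dimension at least two, $W\subset Y$ a prime divisor, and $\delta$ a form on $Y$. There are positive integers $a_1,a_2$ and a form $\theta$ on $W$ with the following property. For all $i,n,j$ and $m\geq1$, if $\CH^{i+1}(Y,\En(-j-a_1m))=0$, then
\[
\rk^i_Y(\delta^m;n,j)\geq m\cdot\rk^i_W(\theta^m;n,j-a_2m).
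\]
\end{thm}
\begin{proof}
Let $b$ be the degree of $\delta$, let $\Gamma$ be its divisor, and let $w$ be the multiplicity of $W$ in $\Gamma$. For some $a>0$, choose $D\in|\OO(a)|$ containing $W$ with multiplicity one.

Both $Y$ and $W$ are smooth at the generic point of $W$. So there is a chart such that $U$ meets $W$, the coordinate $y=x_s$ generates the ideal of $W\cap U$, and $U$ meets no other component of $D$ or $\Gamma$. Raising $\delta_0$ to a power, we may assume that
\begin{equation}\label{divisors}
D\leq W+\Delta,\qquad\Gamma\leq wW+\Delta.
\end{equation}

Write $\cF=\En(-j)$ and $M=(w+1)m$. Let $\OO=\OO_{Y,W}$, a discrete valuation ring with uniformizer $y$. In this proof $\dd l$ denotes the $l$th divided derivative with respect to $y$; it preserves $\OO$. Put
\[
S=\sum_{l=0}^{M-1}(-y)^l\dd l.
\]
For $f\in\OO^\nu$, the rule $\dd l(yf)=y\dd l(f)+\dd{l-1}(f)$ gives
\begin{equation}\label{telescope}
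S(f)\equiv f\pmod y,\qquad S(yf)=(-1)^{M-1}y^M\dd{M-1}(f).
\end{equation}

We define two maps for each of the $m$ integers $l$ with $wm\leq l<M$. The operator $y^lS$ belongs to $B_{3M}$, so it maps $\cF(-5M\Delta)$ into $\cF(-2M\Delta)$. Its values vanish along $W$ to order at least $wm$. By \eqref{divisors} and normality, they lie in $\cF(-m\Gamma)$. If a section vanishes on $W$, then by \eqref{telescope} its image vanishes to order at least $wm+M$, so it lies in $\cF(-m\Gamma-MD)$. Hence $y^lS$ induces
\[
u_l\colon\cF(-5M\Delta)|_W\longrightarrow\cF(-m\Gamma)|_{MD}.
\]
The operator $\dd l$ maps $\cF$ into $\cF(M\Delta)$. Since $l<M$, it maps $y^M\OO^\nu$ into $y\OO^\nu$. Hence it induces
\[
v_l\colon\cF|_{MD}\longrightarrow\cF(M\Delta)|_W.
\]

Let $\mu\colon\cF(-m\Gamma)|_{MD}\to\cF|_{MD}$ be the natural map. Modulo $y$, the element $\dd l(y^{l'}S(f))$ is $0$ if $l<l'$, and is $f$ if $l=l'$. Therefore the $m\times m$ matrix of maps $(v_l\mu u_{l'})$ is triangular, and each diagonal entry is the inclusion
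\[
\cF(-5M\Delta)|_W\longrightarrow\cF(M\Delta)|_W.
\]
This inclusion is multiplication by $\theta^m$, where $\theta=\delta_0^{6(w+1)}|_W$. The rank of a block triangular matrix is at least the sum of the ranks of its diagonal blocks. Our matrix factors through $\mu$, so with $a_2=(w+1)\deg\delta_0$ we obtain
\[
\operatorname{rank}\CH^i(\mu)\geq m\cdot\rk^i_W(\theta^m;n,j-a_2m).
\]

Finally, put $a_1=b+a(w+1)$. The hypothesis says that $\CH^{i+1}(\cF(-m\Gamma-MD))=0$, so $\CH^i(\cF(-m\Gamma))$ surjects onto the source of $\CH^i(\mu)$. The composite of this surjection with $\CH^i(\mu)$ factors through $\CH^i(\cF(-m\Gamma))\to\CH^i(\cF)$. Thus $\rk^i_Y(\delta^m;n,j)\geq\operatorname{rank}\CH^i(\mu)$.
\end{proof}

\section{Positivity}

We now prove the main estimate, which contains Theorem~\ref{effective}.

\begin{thm}\label{growth}
Suppose that $E$ has amplitude $q>0$ on $X$. There are an infinite set $\Sigma'\subseteq\Sigma$ and constants $c,C,\eps>0$ such that
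\[
h^q(X,\En(-j))\geq cj^d\qquad\text{for } n\in\Sigma' \text{ and } C\leq j\leq\eps n.
\]
In characteristic zero, and in setting \textup{(F)}, one can take $\Sigma'=\Sigma$.
\end{thm}

We fix some notation for the proof. Let $Y$ be finite over $X$ and $\cG$ coherent on $Y$. Proposition~\ref{uniform}(1), applied to the direct image of $\cG$, gives $\eps>0$ with
\begin{equation}\label{top}
\CH^i(Y,\En\otimes\cG(-j))=0\qquad(i>q,\ 1\leq j\leq\eps n).
\end{equation}
This is the right exactness of $\CH^q$ that we will use.

Choose a minimal subvariety $Z\subseteq X$ on which $E$ is not $(q-1)$-ample. It has positive dimension. For an integer $a_0\geq1$ put
\[
\Sigma'=\{n\in\Sigma\mid\CH^q(Z,\En(-j))\neq0\text{ for some }1\leq j\leq a_0\}.
\]
If this set were finite for every $a_0$, then \eqref{top} and Lemma~\ref{regular} would show that $E|_Z$ is $(q-1)$-ample. So we fix $a_0$ with $\Sigma'$ infinite. In characteristic zero and in setting (F), Proposition~\ref{uniform}(2) on $Z$, together with \eqref{top}, allows us to choose $a_0$ so that $\Sigma'$ contains all large $n$.

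\begin{defn}
A variety $Y$ that is finite over $X$ has \emph{full growth} if for every form $\delta$ on $Y$ there are $c,\eps>0$ and $C\geq1$ such that
\[
\rk^q_Y(\delta^m;n,j)\geq cm^{\dim Y}\qquad\text{for } n\in\Sigma',\ m\geq1,\ Cm\leq j\leq\eps n.
\]
\end{defn}

In this range $m\leq j$. Hence a shift of $j$ by at most a fixed multiple of $m$ can be absorbed by increasing $C$ and decreasing $\eps$.

\begin{lemma}\label{base}
The variety $Z$ has full growth.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the divisor of any form on $Z$. The sheaf $\OO_\Gamma$ has a finite filtration whose factors are coherent sheaves on proper subvarieties of $Z$, where $E$ is $(q-1)$-ample. By Proposition~\ref{uniform}(1) there is $\eps_0>0$ such that $\CH^q(\Gamma,\En(-j))=0$ for $1\leq j\leq\eps_0n$. In this range, multiplication by the form maps onto $\CH^q(Z,\En(-j))$.

Now let $\delta$ be a form of degree $b$, and fix a chart on $Z$ with $\deg\delta_0=b_0$. Choose $\eps_0$ that works for $\delta$, for $\delta_0$, and for one form of degree one. The last of these forms shows that
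\[
\CH^q(Z,\En(-j))\neq0\qquad\text{for } n\in\Sigma' \text{ and } a_0\leq j\leq\eps_0n.
\]

Put $C=a_0+2b_0$ and $\eps=\eps_0/(1+b+b_0)$. Suppose that $n\in\Sigma'$ and $Cm\leq j\leq\eps n$, and let $\cF=\En(-j+2b_0m)$. Then $\CH^q(Z,\cF)\neq0$, and all the maps in
\[
\CH^q(\cF(-3m\Delta))\to\CH^q(\cF(-2m\Delta))\to\CH^q(\cF(-m\Delta))\to\CH^q(\cF)
\]
are onto. Since $\cF(-2m\Delta)\cong\En(-j)$, Theorem~\ref{bernstein} with $s=\dim Z$ yields
\[
h^q(Z,\En(-j))^2\geq\binom{m+2s}{2s}\geq\frac{m^{2s}}{(2s)!}.
\]
Multiplication by $\delta^m$ is onto as well, so $\rk^q_Z(\delta^m;n,j)=h^q(Z,\En(-j))$.
\end{proof}

\begin{lemma}\label{finite}
Let $f\colon Y'\to Y$ be a finite surjection of varieties of positive dimension, with $Y$ finite over $X$. Then $Y$ has full growth if and only if $Y'$ does.
\end{lemma}
\begin{proof}
Suppose that $Y'$ has full growth, and let $\delta$ be a form on $Y$. Choose a surjection $\OO_Y(-a)^N\to f_*\OO_{Y'}$ with $a\geq0$. By \eqref{top} for its kernel, the induced maps
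\[
\CH^q(Y,\En(-j-a))^N\longrightarrow\CH^q(Y',\En(-j))
\]
are onto for $1\leq j\leq\eps n$. They commute with multiplication by $\delta$. Hence
\[
N\rk^q_Y(\delta^m;n,j+a)\geq\rk^q_{Y'}(f^*\delta^m;n,j)
\]
whenever $j\geq1$ and $j+m\deg\delta\leq\eps n$. So $Y$ has full growth.

Conversely, suppose that $Y$ has full growth, and let $\delta'$ be a form on $Y'$ with divisor $\Gamma'$. The kernel of $\OO_Y\to f_*\OO_{\Gamma'}$ is nonzero, so there is a form $\delta$ on $Y$ such that $\delta'$ divides $f^*\delta$. For large $a$ there is also an $\OO_Y$-linear map $\lambda\colon f_*\OO_{Y'}\to\OO_Y(a)$ with $\theta=\lambda(1)\neq0$. Multiplication by $\theta\delta^m$ on $Y$ is the composite of pull-back to $Y'$, multiplication by $f^*\delta^m$, and $\lambda$. Therefore
\begin{align*}
\rk^q_{Y'}(\delta'^{\,m};n,j)&\geq\rk^q_{Y'}(f^*\delta^m;n,j)\\
&\geq\rk^q_Y(\theta\delta^m;n,j-a)\geq\rk^q_Y((\theta\delta)^m;n,j-a).
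\end{align*}
Applying the hypothesis to the form $\theta\delta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Choose a chain of subvarieties $Z=Y_0\subset Y_1\subset\dots\subset Y_N=X$, each of codimension one in the next. We show by induction that they all have full growth, starting from Lemma~\ref{base}.

Assume that $Y_l$ has full growth. Let $Y$ be the normalization of $Y_{l+1}$, and let $W\subset Y$ be a prime divisor mapping onto $Y_l$. By Lemma~\ref{finite}, $W$ has full growth. Let $\delta$ be a form on $Y$, and take $a_1,a_2,\theta$ from Theorem~\ref{layers}. For $C$ large and $\eps$ small, the vanishing hypothesis of that theorem with $i=q$ holds for $Cm\leq j\leq\eps n$, by \eqref{top}. For $n\in\Sigma'$ we get
\[
\rk^q_Y(\delta^m;n,j)\geq m\cdot\rk^q_W(\theta^m;n,j-a_2m)\geq cm^{\dim W+1}.
\]
Thus $Y$ has full growth, and so does $Y_{l+1}$ by Lemma~\ref{finite}.

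In particular, $X$ has full growth. Take any form on $X$, with its constants $c,C,\eps$. For $C\leq j\leq\eps n$ put $m=\lfloor j/C\rfloor\geq j/(2C)$. Then $h^q(X,\En(-j))\geq c(j/2C)^d$ for $n\in\Sigma'$. When $\Sigma'$ contains all large $n$, decreasing $\eps$ gives the last assertion.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem~\ref{main}]
Replacing $A$ by a power only rescales $t$, so we assume that $A=\OO(1)$ is very ample. We work in setting (P) with $E=L$.

We begin with the last assertion. Take $\Sigma',c,\eps$ from Theorem~\ref{growth}, and let $0<t<\eps$ be rational with denominator $v$. For $n\in\Sigma'$ put $n'=v\lfloor n/v\rfloor$. For large $n$, Lemma~\ref{estimate} and Theorem~\ref{growth} give
\[
h^q(L^{n'}(-tn'))\geq h^q(L^n(-tn'))-O(n^{d-1})\geq c(tn')^d-O(n^{d-1}).
\]
Hence $\hh^q(L-tA)\geq d!\,ct^d$.

If $L$ is not $q$-ample, then its amplitude exceeds $q$, and the bound just proved contradicts (3). So (3) implies (1). Clearly (2) implies (3).

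Assume (1). For every nef line bundle $M$, the sheaf $M(-j)$ is $(\rho+j)$-regular. By Proposition~\ref{uniform}(1) and Lemma~\ref{regular}, there is a rational $\tau>0$, independent of $M$, such that
\[
\CH^i(L^n\otimes M(-j))=0\qquad(i>q,\ 1\leq j\leq\tau n).
\]
Consequently $\hh^i(L-\tau A+M)=0$ for all $i>q$ and every ample $\mathbb Q$-line bundle $M$. In other words, $\hh^i$ vanishes on the translate of the ample cone by $L-\tau A$. This is an open set containing $L$, which proves (2).
\end{proof}

Following \cite{Tot}, a class in $N^1(X)_{\mathbb R}$ is called $q$-ample if it has the form $cL+\alpha$, where $c>0$, $L$ is a $q$-ample line bundle, and $\alpha$ is an ample class.

\begin{cor}\label{real}
A class $\zeta\in N^1(X)_{\mathbb R}$ is $q$-ample if and only if $\hh^i$ vanishes near $\zeta$ for all $i>q$.
\end{cor}
\begin{proof}
If $\zeta=cL+\alpha$, then $\zeta/c$ lies in the open set found at the end of the last proof. So does $\zeta/c'$ for a rational $c'$ close to $c$, and we conclude by homogeneity. Conversely, if the functions vanish on an open neighborhood of $\zeta$, choose a rational class $\zeta'$ in it with $\zeta-\zeta'$ ample. By Theorem~\ref{main}, a positive multiple of $\zeta'$ is the class of a $q$-ample line bundle.
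\end{proof}

On a smooth variety, duality gives a criterion at both ends of the range of degrees.

\begin{cor}
Let $X$ be smooth, $L$ a line bundle, and $0\leq a\leq b\leq d$. The following are equivalent:
\begin{enumerate}
\item $\hh^i$ vanishes near $L$ for all $i\notin[a,b]$,
\item for every vector bundle $\cG$, one has $\CH^i(X,L^n\otimes\cG)=0$ for all $i\notin[a,b]$ and $n\gg0$.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma~\ref{regular}, $q$-ampleness can be tested on vector bundles. So by Serre duality, (2) says that $L$ is $b$-ample and $L^{-1}$ is $(d-a)$-ample. Serre duality and Lemma~\ref{estimate} also give $\hh^i(M)=\hh^{d-i}(-M)$. Now apply Theorem~\ref{main} to $L$ and $L^{-1}$.
\end{proof}

\section{Behavior of Frobenius pull-backs}

We return to the kind of limits considered in \cite{DS}, and work in setting (F). The existence argument below is the usual one of Hilbert--Kunz theory (\cite{Mon,Sei}).

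\begin{proof}[Proof of Corollary~\ref{frob}]
We may assume that $d>0$. Resolve $E$ by finite sums of powers of $\OO(1)$. The kernels in the resolution are vector bundles, so it stays exact after Frobenius pull-back and after tensoring with any sheaf. Lemma~\ref{estimate} now gives $h^i(\En\otimes\cG(j))=O(n^{d-1})$ whenever $j=O(n)$ and $\cG$ is a fixed sheaf with support of dimension less than $d$. In particular, a bounded change of $j$ changes $h^i(\En(j))$ by $O(n^{d-1})$.

The sheaf $F_*\OO_X$ has rank $p^d$. So for some $a$ there is an injection $\OO(-a)^{p^d}\to F_*\OO_X$ whose cokernel has support of dimension less than $d$. By the projection formula,
\[
h^i(E^{[pn]}(pj))=h^i(\En(j)\otimes F_*\OO_X)=p^dh^i(\En(j))+O(n^{d-1}).
\]
Consecutive terms of the sequence defining $\varphi^i_E(t)$ thus differ by $O(p^{-e})$, and the limit exists.

If the Frobenius amplitude is at most $q$, the asserted vanishing follows from Proposition~\ref{uniform}(1). If it equals $i>q$, then Theorem~\ref{growth} gives $\varphi^i_E(t)\geq ct^d$ for all small $t>0$.
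\end{proof}

Summing over all twists leads to the limits introduced by Brenner (\cite{Bre}). By \cite[Corollary~1.3]{DS}, the lower limit in the next statement is a limit when $X$ satisfies $(S_{q+2})$.

\begin{cor}
If $E$ has Frobenius amplitude $q$ with $0<q<d$, then
\[
\liminf_{e\to\infty}\frac{\sum_{j\in\mathbb Z}h^q(X,(F^{e*}E)(j))}{p^{e(d+1)}}>0.
\]
\end{cor}
\begin{proof}
Sum the estimate of Theorem~\ref{growth} over $C\leq j\leq\eps p^e$.
\end{proof}

\appendix
\section{Examples}

The first two examples show that the exponent $d$ cannot be lowered. The third shows that the result is specific to the extreme degree.

\begin{eg}\label{sharp}
Let $1\leq q\leq d$ and $V=\OO\oplus\OO(1)^{d-q}$ on $\mathbb P^q$. Let $X=\mathbb P(V)$ be the bundle of rank one quotients, $L$ the tautological line bundle, and $A$ the product of $L$ with the pull-back of $\OO_{\mathbb P^q}(1)$. For $j\geq1$ and $n\geq2j$ we have
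\[
\CH^i(X,L^n\otimes A^{-j})=\CH^i\big(\mathbb P^q,(\operatorname{Sym}^{n-j}V)(-j)\big).
\]
This vanishes for $i>q$, and for $i=q$ it has dimension $\binom{j-1+d-q}{d}$. So $L$ has amplitude $q$, and $\hh^q(L-tA)=t^d$ for $0<t\leq1/2$. Note also that $\hh^i(L)=0$ for all $i>0$, so the values at $L$ alone do not detect the amplitude.
\end{eg}

\begin{eg}
Let $E$ be the tangent bundle of $\mathbb P^d$ in characteristic $p$, with $d\geq2$. The Euler sequence gives $0\to\OO\to\OO(n)^{d+1}\to\En\to0$. For $1\leq j\leq n$ it follows that $\CH^d(\En(-j))=0$ and $h^{d-1}(\En(-j))=\binom{j-1}{d}$. Thus $E$ has Frobenius amplitude $d-1$, and $\varphi^{d-1}_E(t)=t^d/d!$ for $0<t\leq1$.
\end{eg}

\begin{eg}
Let $X$ be a complex abelian surface of Picard number one. Every line bundle is ample, anti-ample or numerically trivial, so $\hh^1$ is identically zero. Nevertheless $\CH^1(X,L^n)\neq0$ for all $n$ when $L=\OO_X$. This bundle has amplitude $2$, so asymptotic vanishing in a degree below the amplitude need not imply actual vanishing.
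\end{eg}

\end{document}
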